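\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\rot}{\operatorname{rot}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\h}{\mathbf h}
\newcommand{\HH}{\mathbf H}
\newcommand{\A}{\mathbf A}
\newcommand{\F}{\mathbf F}
\newcommand{\z}{\mathbf z}
\newcommand{\n}{\mathbf n}
\newcommand{\x}{\mathbf x}
\newcommand{\uu}{\mathbf u}
\newcommand{\vv}{\mathbf v}
\newcommand{\w}{\mathbf w}
\newcommand{\dd}{\mathbf d}
\newcommand{\W}{\mathbf W}
\newcommand{\V}{\mathbf V}
\newcommand{\Z}{\mathbf Z}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cO}{\mathcal O}

\begin{document}

\title{On the realization of the 4/5 and 2/15 laws and the Onsager exponent in electron magnetohydrodynamic turbulence}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Weak solutions of three-dimensional ideal electron magnetohydrodynamics are constructed which change their magnetic helicity and are H\"older continuous, uniformly in time, with every exponent below $1/3$. Since helicity is conserved above $1/3$, this determines the Onsager exponent for helicity in the H\"older scale. The same result is obtained for ideal Hall magnetohydrodynamics. With a steady monochromatic force, homogeneous isotropic ensembles of solutions are found in which the 4/5 and 2/15 laws hold with arbitrary nonzero fluxes of helicity and energy, and the structure function of each order $p>0$ has exponent exactly $p/3$.
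\end{abstract}

PACS numbers: 52.35.Ra, 52.30.Cv, 47.27.Ak

\medskip

Kolmogorov's 4/5 law \cite{kolm} fixes a triple correlation in terms of a flux, but it does not show that the equations of motion admit solutions carrying that flux. For an ideal fluid this is the subject of Onsager's conjecture \cite{onsager}. Energy is conserved if the H\"older exponent of the velocity exceeds $1/3$ \cite{cet}, and it need not be conserved below $1/3$. The second statement was proved by Isett \cite{isett} using convex integration \cite{dls}, and in two dimensions by Giri and Radu \cite{gr}. Giardi and Sz\'ekelyhidi recently proved its analogue for the energy and cross-helicity of ideal MHD \cite{gs}. In that system every continuous solution conserves magnetic helicity.

In electron magnetohydrodynamics (EMHD) \cite{kingsep} helicity plays a different part. Chkhetiani \cite{chk} found that in isotropic turbulence the 4/5 law contains the helicity flux, while the energy flux enters a 2/15 law. Relations of this kind were later obtained for Hall MHD \cite{galtier} and, without isotropy, for weak solutions \cite{wyc}. Helicity is conserved by weak solutions in $L^3_tB^{1/3}_{3,c(\mathbb N)}$, and hence at H\"older exponents above $1/3$, in both EMHD and Hall MHD \cite{ds,dkl,wyy}. In the opposite direction, Dai and Liu \cite{dl} constructed EMHD solutions with variable helicity in $C_tH^\alpha$ for a small $\alpha>0$. Dai \cite{dai} constructed intermittent solutions in $L^s_tW^{1,\infty}$, $s<4/3$, and in $L^\infty_tW^{1,p}$, $p<6/5$. Continuous solutions with a prescribed energy profile are reported in \cite{notes}. To our knowledge, no positive H\"older exponent, uniform in time, has been reached for solutions that change their helicity. Here all exponents below $1/3$ are reached, and the laws of \cite{chk} are realized with nonzero fluxes.

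In units where $c/4\pi ne=1$, ideal EMHD with a force $\F$ reads
\begin{equation}\label{emhd}
\partial_t\h+\cL(\h\otimes\h)=\F,\qquad \dv\h=0,\qquad \cL S:=\rot\dv S ,
\end{equation}
since $\cL(\h\otimes\h)=\rot[\rot\h\times\h]$. The fields $\h$ and $\F$ are solenoidal, $2\pi$-periodic in space and of zero mean, and $\A=\rot^{-1}\h$. A solution is a continuous field satisfying (\ref{emhd}) in the sense of distributions. It is \emph{of class $C^{1/3-}$} if for every $\beta<1/3$ one has $|\h(\x',t)-\h(\x,t)|\le C_\beta|\x'-\x|^\beta$ for all $\x,\x',t$. The field
\[
\z=(0,\sin x_1,\cos x_1),\qquad \rot\z=\z,
\]
is a steady solution for $\F=0$. We shall prove three statements.

(i) \emph{For any $y_0,y_1\in[1,2]$ there are $T>0$ and a solution of class $C^{1/3-}$ with $\F=0$ and $|\h|\ge1/2$ which equals $y_0\z$ for $t\le0$ and $y_1\z$ for $t\ge T$. Its mean helicity changes from $y_0^2$ to $y_1^2$.}

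(ii) \emph{The same is true for ideal incompressible Hall MHD, with ion velocity $\uu=-\A$.}

(iii) \emph{For any nonzero $\bar\varepsilon_m$ and $\bar\eta_m$ there is a solution of class $C^{1/3-}$, periodic in time and (with a suitable period) in space, which is driven by a steady monochromatic force with injection rates $\langle\h\cdot\F\rangle=\bar\varepsilon_m$ and $\langle\A\cdot\F\rangle=\bar\eta_m$. It obeys the laws (\ref{laws}) and the scaling (\ref{zeta}) below.}

Let us first verify the laws of \cite{chk} for any continuous time-periodic solution with a smooth steady force. As in \cite{eyink}, angular averaging replaces isotropy. Put $\h'=\h(\x+r\n,t)$, $h_l=\h\cdot\n$, $\delta\h=\h'-\h$, and let $\langle\cdot\rangle$ be the average over $\x$, $t$ and the unit vector $\n$. Define
\[
Y=\langle h_l\,\h\cdot\h'\rangle,\qquad L=\langle h_l^2h_l'\rangle,\qquad J=\langle h_l\,\n\cdot[\h\times\h']\rangle,
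\]
and $e(r)=\langle\F\cdot\h'\rangle$, $g(r)=\langle\rot^{-1}\F\cdot\h'\rangle$. The last two functions are smooth and even, with $e(0)=\bar\varepsilon_m$ and $g(0)=\bar\eta_m$.

Let $\phi$ be a smooth radial kernel of compact support. The quantities $\int\A\cdot(\phi*\h)$ and $\int\h\cdot(\phi*\h)$ are differentiable and periodic in $t$, so their derivatives have zero mean. We insert (\ref{emhd}), move the derivatives onto $\phi$, and use $\partial_j\partial_k\phi=r(\phi'/r)'n_jn_k+(\phi'/r)\delta_{jk}$. The term with $\delta_{jk}$ drops out because $h_ih_j$ is symmetric, and we obtain
\[
\int_0^\infty\!\phi'Yr^2dr=\int_0^\infty\!\phi g\,r^2dr,\qquad
\int_0^\infty\!(\phi'/r)'Jr^3dr=\int_0^\infty\!\phi e\,r^2dr .
\]
Either $\phi'$ or $(\phi'/r)'$ can be an arbitrary test function on $(0,\infty)$. Also, the correlation $\overline{h_ih_jh'_k}$, averaged over $\x$ and $t$, is solenoidal in the index $k$, and this can be tested against $\phi(r)r_ir_j$. These three identities give
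\[
r^2Y=-\int_0^r s^2g\,ds,\qquad r^3J=\int_0^r s\int_0^s s_1^2e(s_1)\,ds_1\,ds,\qquad (r^4L)'=2r^3Y .
\]
Interchanging the two points shows that $\langle\delta h_l^3\rangle=6L$ and $\langle\delta h_l\,\n\cdot[\h'\times\h]\rangle=2J$. Hence
\begin{equation}\label{laws}
\langle\delta h_l^3\rangle=-\frac45\bar\eta_m r+O(r^3),\qquad
\langle\delta h_l\,\n\cdot[\h'\times\h]\rangle=\frac2{15}\bar\varepsilon_m r^2+O(r^4).
\end{equation}
The difficulty is to produce solutions for which the right-hand sides do not vanish.

We do this by adding waves on successively smaller scales. The general scheme is that of \cite{dls}, and the averaging along a flow and the inversion of the divergence follow \cite{isettbook}. Wave vectors perpendicular to the local field, coordinates adapted to it, and separate estimates of parallel derivatives were used for ideal MHD in \cite{gs}; see also \cite{epp} for steady flows. Switching waves on at different times, with a corrector for the resulting oscillation, comes from \cite{cl,gr} and was applied to EMHD in \cite{dai}.

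The feature of EMHD which we exploit is the following. A wave of wavenumber $\sigma$ has a potential $\sigma$ times smaller than its field, so it can be switched on and off very quickly. It can be made to live so briefly that the background field does not have time to move.

Below, $\|\cdot\|$ is the supremum norm and $D_\h=\h\cdot\nabla$. A field has \emph{degree} at most $\lambda$ if it contains only wavenumbers $|\mathbf k|\le\lambda$. Each spatial derivative of such a field costs a factor of order $\lambda$ (Bernstein's inequality).

Consider pairs $(\h,R)$ on an interval $[0,T]$, $T\ge1$. The field $\h$ is solenoidal, of zero mean and Lipschitz in $t$, and the symmetric tensor $R$ is measurable in $t$. We call such a pair a \emph{state of type} $(\lambda,a,b)$ if $\h$ and $R$ have degree at most $\lambda$ and, with $\mu=a\lambda$,
\begin{gather}
\partial_t\h+\cL(\h\otimes\h)=\F+\cL R,\label{relax}\\
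\|\nabla\h\|\le\mu,\qquad \|D_\h^j\h\|\le a\mu^j\ \ (j=1,2),\qquad \|R\|\le b^2,\qquad \|D_\h R\|\le b^2\mu .\label{state}
\end{gather}
Thus $\lambda$ is the wavenumber across the field and $\mu$ is the wavenumber along it. Everything rests on the following step.

\medskip
\noindent\emph{For each $\gamma\in(0,1/100]$ there is a number $\lambda_*(\gamma)$ with this property. Let $\lambda\ge\lambda_*(\gamma)$ and $N=\lambda^\gamma$. Let $(\h,R)$ be a state of type $(\lambda,a,b)$ whose force has degree at most $2\lambda$, and suppose that}
\begin{equation}\label{hyp}
\lambda^{-1/3}\le a\le1,\qquad N^{-1/3}a\le b\le a,\qquad \tfrac12\le|\h|\le3,\qquad \|\F\|\le\mu^{3/2}.
\end{equation}
\emph{Then there is a state $(\h_+,R_+)$ of type $(N\lambda,b,b_+)$ with the same force, such that $\h_+$ has degree at most $N\lambda/2$, $\h_+=\h$ at $t=0$ and $t=T$, and}
\begin{equation}\label{step}
b_+^2=abN^{\gamma-1},\qquad \|\h_+-\h\|\le N^\gamma b,\qquad \|\A_+-\A\|\le b/\lambda .
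\end{equation}

To prove this we set
\[
M=N^{\gamma/2},\qquad \sigma=N\lambda/M,\qquad \nu=b\sigma,\qquad \rho=b\mu/\sigma .
\]
Here $\sigma$ and $\nu$ will be the new perpendicular and parallel wavenumbers, and $\rho$ the size of the new stress. From (\ref{hyp}) we get $a^2\lambda\le b^2\sigma$, and therefore
\begin{equation}\label{ineq}
\lambda^{2/3}\le\mu\le\nu,\qquad a\mu\le b\nu,\qquad b^2\lambda/\sigma\le\rho .
\end{equation}
Constants in the sign $\lesssim$ depend only on $\gamma$ and on the number of derivatives.

We divide $[0,T]$ into equal intervals of length $\tau$, where $1/2\le\sigma\mu\tau\le1$, and work on one of them, $I=[t_0,t_0+\tau]$. The perturbation will vanish at both ends of $I$. Let $\HH=\h(t_0)$ and $D=\HH\cdot\nabla$. We use the following classes, in which the bounds hold for all $k\ge0$, uniformly in $t\in I$:
\begin{align*}
f\in\cS_1(G):&\quad \|\nabla^kf\|+\nu^{-1}\|\nabla^kDf\|\lesssim G\lambda^k,\\
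f\in\cS_2(G):&\quad \|\nabla^kf\|+\mu^{-1}\|\nabla^kDf\|+(\mu\nu)^{-1}\|\nabla^kD^2f\|\lesssim G\lambda^k,\\
f\in\cO_j(G):&\quad \|\nabla^kD^if\|\lesssim G\sigma^k\nu^i\qquad(0\le i\le j).
\end{align*}
The sizes $G$ multiply under products. One has $\cS_2(G)\subset\cS_1(G)$ and $\cS_j(G)\subset\cO_j(G)$, and $D$ maps $\cS_2(G)$ into $\cS_1(G\mu)$. Smooth functions of elements of $\cS_2(1)$ belong to $\cS_2(1)$. The identity
\begin{equation}\label{comm}
D\partial_if=\partial_iDf-\partial_i\HH\cdot\nabla f
\end{equation}
gives $\|D\nabla\HH\|\lesssim\lambda a\mu+\mu^2\lesssim\mu^2$, so that $\nabla\HH\in\cS_1(\mu)$. The same identity then shows that $\nabla$ multiplies the size by $\lambda$ in $\cS_1,\cS_2$ and by $\sigma$ in $\cO_1,\cO_2$.

Let us check that the field changes little during $I$. By (\ref{relax}), $\partial_t\h=\F+\cL R-\rot D_\h\h$. For $f$ of degree $O(\lambda)$, the analogue of (\ref{comm}) gives $\|D_\h\nabla f\|\lesssim\lambda(\|D_\h f\|+\mu\|f\|)$. Consequently
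\begin{equation}\label{dt}
\begin{split}
\|\partial_t\h\|&\lesssim\mu^{3/2}+\lambda^2b^2+\lambda a\mu\lesssim\mu^2,\\
\|D_\h\partial_t\h\|&\lesssim\lambda\mu^{3/2}+\lambda^2b^2\mu+\lambda a\mu^2\lesssim\mu^3 .
\end{split}
\end{equation}
Thus $\dd=\h-\HH$ satisfies $\|\dd\|\lesssim\mu^2\tau\le\mu/\sigma$. Since $D=D_\h-\dd\cdot\nabla$, for $f$ of degree $O(\lambda)$ we have $\|Df-D_\h f\|\lesssim\mu\|f\|$. We apply this to $\partial_t\h$, $D_\h\h$ and $R$, and integrate the first bound in time. The result is
\begin{equation}\label{frozen}
\dd\in\cS_1(\mu/\sigma),\quad \nabla\h\in\cS_1(\mu),\quad D_\h\h\in\cS_1(a\mu),\quad \|\nabla^kDR\|\lesssim b^2\mu\lambda^k .
\end{equation}

Next we average the stress along the lines of $\HH$. Let $X_s$ be the flow of $\HH$. By Gronwall's inequality, $\|\nabla^kX_s\|\lesssim\lambda^{k-1}$ for $k\ge1$ and $|s|\le1/\mu$. Put
\[
R_*=\nu\int_0^{1/\nu}R\circ X_s\,ds,\qquad \bar R=\frac1\tau\int_IR_*\,dt .
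\]
Since $\partial_s(f\circ X_s)=(Df)\circ X_s=D(f\circ X_s)$, we have $D^2R_*=\nu\,[(DR)\circ X_{1/\nu}-DR]$, and $R-R_*$ is an average of integrals of $DR$ over lengths at most $1/\nu$. As $b^2\mu/\nu=\rho$, it follows from (\ref{frozen}) that
\begin{equation}\label{moll}
R_*,\ \bar R\in\cS_2(b^2),\qquad \|\bar R\|\le b^2,\qquad R-R_*\in\cS_1(\rho).
\end{equation}

We now choose the phases of the waves. Fix a small absolute constant $\theta$. From a cubic grid with an even number of cells per side, form smooth functions $\chi_m$ with $\sum\chi_m^2=1$ and $\|\nabla^k\chi_m\|\lesssim\mu^k$. Each $\chi_m$ is supported in a ball $U_m$ of radius $\theta/\mu$ with center $\x_m$. By the parity of the grid point, these functions fall into eight families, and the supports within one family are disjoint. By (\ref{state}), $\chi_m\in\cS_2(1)$.

In $U_m$ take an orthonormal frame $\mathbf e_1,\mathbf e_2,\mathbf e_3$ with $\mathbf e_3$ along $\HH(\x_m)$. Consider the map $(\mathbf y,s)\mapsto X_s(\x_m+\mathbf y)$ for $\mathbf y\perp\mathbf e_3$ and $|\mathbf y|,|s|\le10\theta/\mu$. Its differential is within $O(\theta)$ of the constant isomorphism $(\mathbf y,s)\mapsto\mathbf y+s\HH(\x_m)$. For small $\theta$ it is therefore a diffeomorphism onto a set containing $U_m$. The derivatives of order $k\ge1$ of the map and of its inverse are $O(\lambda^{k-1})$.

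Let $\mathbf p_1,\dots,\mathbf p_6$ be the vectors $(\mathbf e_i\pm\mathbf e_{i'})/\sqrt2$, $i<i'$, and let $\mathbf k_j$ be a unit vector perpendicular to $\mathbf p_j$ and $\mathbf e_3$. Omitting the index $m$, we define on $U_m$
\[
\varphi_j=\mathbf k_j\cdot\mathbf y(\x),\qquad \xi_j=\nabla\varphi_j,\qquad \mathbf q_j=\mathbf p_j-\frac{\mathbf p_j\cdot\xi_j}{|\xi_j|^2}\,\xi_j .
\]
Then $D\varphi_j=0$, $\xi_j=\mathbf k_j+O(\theta)$, $\mathbf q_j=\mathbf p_j+O(\theta)$ and $\mathbf q_j\perp\xi_j$. By (\ref{comm}), $(D\xi_j)_i=-\partial_i\HH\cdot\xi_j$, so $\xi_j\in\cS_2(1)$ on $U_m$. Since $De^{i\sigma\varphi_j}=0$, multiplication by $e^{\pm i\sigma\varphi_j}$ preserves the classes $\cO_1(G)$ and $\cO_2(G)$ for functions supported in $U_m$.

The tensors $\mathbf p_j\otimes\mathbf p_j$ form a basis of the symmetric tensors, and their sum is $2\,\mathrm{Id}$. For small $\theta$, the $\mathbf q_j\otimes\mathbf q_j$ also form a basis, in which all coordinates of $\mathrm{Id}$ exceed $1/4$. Hence, for a large absolute constant $K$, the equation
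\begin{equation}\label{geom}
\sum_jc_j\,\mathbf q_j\otimes\mathbf q_j=K\,\mathrm{Id}-\bar R/b^2
\end{equation}
has a solution with $c_j\ge1$ and $c_j^{1/2}\in\cS_2(1)$.

Choose 48 smooth functions of $t$ with disjoint supports inside $I$, each with mean square 1 over $I$, size $O(1)$ and derivative $O(1/\tau)$. Assign one of them to each pair consisting of a family and an index $j$, and denote by $g_{mj}$ the function assigned to $\chi_m$ and $j$. Put
\[
\W_{mj}=b\chi_m(c_j/2)^{1/2}\mathbf q_j\in\cS_2(b),\qquad
\V_{mj}=\frac{i\,\xi_j\times\W_{mj}}{\sigma|\xi_j|^2}\in\cS_2(b/\sigma).
\]
The wave and its potential are
\begin{equation}\label{wave}
\alpha=\sum g\V e^{i\sigma\varphi}+\mathrm{c.c.},\qquad
\w=\rot\alpha=\sum g(\W+\rot\V)e^{i\sigma\varphi}+\mathrm{c.c.}\in\cO_2(b),
\end{equation}
where the sums run over $m$ and $j$. At any point $(\x,t)$ at most one term is nonzero, so different waves do not interact. Since $\rot\V\in\cS_2(b\lambda/\sigma)$, we have, up to a tensor in $\cO_1(\rho)$,
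\begin{equation}\label{ww}
\w\otimes\w=Q+\Big(\sum g^2\,\W\otimes\W e^{2i\sigma\varphi}+\mathrm{c.c.}\Big),\qquad Q=2\sum g^2\,\W\otimes\W\in\cS_2(b^2).
\end{equation}
By (\ref{geom}), the mean of $Q$ over $I$ equals $Kb^2\,\mathrm{Id}-\bar R$.

Oscillating errors are converted into stresses by the following rule. \emph{If $\Z\in\cS_1(G)$ is supported in $U_m$ and $\kappa=1$ or $2$, then $\rot(\Z e^{i\kappa\sigma\varphi})=\cL E$ for a symmetric $E\in\cO_1(G/\sigma)$.} Indeed, the symmetric tensor
\[
\Theta=\frac{\Z\otimes\xi+\xi\otimes\Z}{|\xi|^2}-\frac{(\Z\cdot\xi)\,\xi\otimes\xi}{|\xi|^4}
\]
satisfies $\Theta\xi=\Z$, and so
\[
\Z e^{i\kappa\sigma\varphi}=\dv\Big(\frac{\Theta e^{i\kappa\sigma\varphi}}{i\kappa\sigma}\Big)-\frac{\dv\Theta}{i\kappa\sigma}\,e^{i\kappa\sigma\varphi}.
\]
The amplitude of the last term is in $\cS_1(G\lambda/\sigma)$. After a number of repetitions depending only on $\gamma$, it is in $\cS_1(G\sigma^{-2})$. To the remaining vector field $\mathbf f$ we apply $\mathcal R\mathbf f=\nabla\Delta^{-1}\mathbf f+(\nabla\Delta^{-1}\mathbf f)^{\rm T}$. This is a convolution with an integrable kernel, and $\cL\mathcal R\mathbf f=\rot\mathbf f$. The derivative $D$ of $\mathcal R\mathbf f$ costs at most $\sigma$, which proves the rule. The same proof applies to a sum of terms with disjoint supports.

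We use the rule for three expressions. The amplitudes of $\partial_t\alpha$ are in $\cS_1(b/\sigma\tau)=\cS_1(b\mu)$. Those of $\dv(\HH\otimes\w+\w\otimes\HH)=D\w+\w\cdot\nabla\HH$ are in $\cS_1(b\mu)$, because $D\varphi=0$. Finally, $\W\cdot\xi=0$ gives $\dv(\W\otimes\W e^{2i\sigma\varphi})=e^{2i\sigma\varphi}\dv(\W\otimes\W)$, with amplitude in $\cS_1(b^2\lambda)\subset\cS_1(b\mu)$. Together with (\ref{ww}) this yields
\begin{equation}\label{E1}
\partial_t\w+\cL(\HH\otimes\w+\w\otimes\HH+\w\otimes\w)=\cL(Q+E_1),\qquad E_1\in\cO_1(\rho).
\end{equation}

The tensor $Q$ cancels $R_*$ only on average over $I$. The oscillating part is removed by the corrector
\begin{equation}\label{corr}
\vv=-\cL S,\qquad S(t)=\int_{t_0}^t(R_*+Q-Kb^2\,\mathrm{Id})\,dt'\in\cS_2(b^2\tau).
\end{equation}
It vanishes at both ends of $I$ and satisfies $\partial_t\vv=-\cL(R_*+Q)$. Since $b^2\tau\lambda\le b/\sigma$, we have $\vv\in\cS_2(b\lambda/\sigma)$.

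The product $\HH\otimes\vv$ is too large to be included in the new stress, but its divergence has a cancellation. Write $v_i=\partial_j\partial_kC_{ijk}$, where $C_{ijk}=-\varepsilon_{ijl}S_{lk}$, and apply the identity
\[
f\,\partial_j\partial_kC=\partial_j\partial_k(fC)-\partial_j(C\partial_kf)-\partial_k(C\partial_jf)+C\,\partial_j\partial_kf
\]
to both terms of $\partial_l(H_lv_i+H_iv_l)$. The terms in which $\HH$ is not differentiated are $\partial_l\partial_j\partial_k(H_lC_{ijk})=\partial_j\partial_kDC_{ijk}$ and $\partial_l\partial_j\partial_k(H_iC_{ljk})$. The latter vanishes because $C_{ljk}$ is antisymmetric in $l,j$. Hence
\[
\partial_l(H_lv_i+H_iv_l)=\partial_j\partial_kP_{ijk}+\partial_l\big(C_{ijk}\partial_j\partial_kH_l+C_{ljk}\partial_j\partial_kH_i\big).
\]
Here $P\in\cS_1(\mu b^2\tau)$ is a linear combination of $DC$ and of products of $C$ with $\nabla\HH$, and it may be symmetrized in $j,k$. The last bracket is symmetric in $i,l$. Furthermore,
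\[
\partial_j\partial_kP_{ijk}=\partial_j\big[\partial_k(P_{ijk}+P_{jik}-P_{kij})\big],
\]
and the square bracket is symmetric in $i,j$. Both brackets belong to $\cS_1(\lambda\mu b^2\tau)$, and $\lambda\mu b^2\tau\le b^2\lambda/\sigma\le\rho$. Thus, with a symmetric $E_2$,
\begin{equation}\label{E2}
\cL(\HH\otimes\vv+\vv\otimes\HH)=\cL E_2,\qquad E_2\in\cS_1(\rho).
\end{equation}

By (\ref{E1})--(\ref{E2}), the field $\tilde\h=\h+\vv+\w$ satisfies (\ref{relax}) with the stress
\[
\tilde R=R-R_*+E_1+E_2+\dd\otimes(\vv+\w)+(\vv+\w)\otimes\dd+\vv\otimes\w+\w\otimes\vv+\vv\otimes\vv .
\]
By (\ref{ineq}), (\ref{frozen}) and (\ref{moll}), every term is in $\cO_1(\rho)$.

We also need derivatives along the new field. Since $\mu/\sigma\le b$, we have $\tilde\h-\HH=\dd+\vv+\w\in\cO_1(b)$. It follows that $\tilde D=\tilde\h\cdot\nabla$ maps $\cO_j(G)$ into $\cO_{j-1}(G\nu)$ for $j=1,2$. Using (\ref{frozen}) and $a\mu\le b\nu$, we find
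\[
\tilde D\tilde\h=D_\h\h+(\vv+\w)\cdot\nabla\h+\tilde D(\vv+\w)\in\cO_1(b\nu).
\]
Altogether, on all of $[0,T]$,
\begin{equation}\label{tilde}
\|\nabla\tilde\h\|\lesssim\nu,\qquad \|\tilde D^j\tilde\h\|\lesssim b\nu^j\ \ (j=1,2),\qquad \|\tilde R\|\lesssim\rho,\qquad \|\tilde D\tilde R\|\lesssim\rho\nu .
\end{equation}

It remains to restore the bound on the degree. Let $\Lambda=N\lambda=M\sigma$, and let $\Pi$ be a smooth Fourier cutoff equal to 1 for $|\mathbf k|\le\Lambda/4$ and to 0 for $|\mathbf k|\ge\Lambda/2$. For large $\lambda$ it leaves $\h$ and $\F$ unchanged. The pair
\[
\h_+=\Pi\tilde\h,\qquad R_+=\Pi(\tilde R-\tilde\h\otimes\tilde\h)+\h_+\otimes\h_+
\]
satisfies (\ref{relax}) and has degree at most $\Lambda$.

Each $f$ among $\tilde\h$, $\tilde R$, $\tilde\h\otimes\tilde\h$ obeys $\|\nabla^kf\|\lesssim\sigma^k$, whence $\|f-\Pi f\|_{C^2}\lesssim\Lambda^2M^{-k}$ for every $k\ge2$. We choose $k$, depending on $\gamma$, so that this is $O(\lambda^{-20})$. The left-hand sides of (\ref{tilde}) then change by $O(\lambda^{-10})$, whereas all right-hand sides exceed $\lambda^{-1}$. So (\ref{tilde}) holds for $(\h_+,R_+)$ as well.

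The new parameters are $\mu_+=b\Lambda=M\nu$ and $b_+^2=M\rho$. For large $\lambda$ the factor $M$ absorbs all constants, and (\ref{state}) follows. Finally, $\h_+-\h=\Pi(\vv+\w)=\rot\Pi(\alpha-\dv S)$ is $O(b)$, and $\|\alpha-\dv S\|\lesssim b/\sigma$. The operator $\rot^{-1}\rot\Pi$ has norm $O(\log\Lambda)$ on bounded fields. This gives (\ref{step}) and completes the proof of the step.

Let us iterate it. We enlarge $\lambda_*(\gamma)$ so that $N\ge10^4$ and $N^{\gamma/3}\ge2$ whenever $\lambda\ge\lambda_*(\gamma)$. Starting from $\gamma_0=1/100$, $\lambda_0\ge\lambda_*(\gamma_0)$ and $a_0=1$, put
\[
N_q=\lambda_q^{\gamma_q},\qquad \lambda_{q+1}=N_q\lambda_q,\qquad a_{q+1}=a_qN_q^{-1/3+2\gamma_q}.
\]
Set $\gamma_{q+1}=\gamma_q/2$ if $\lambda_{q+1}\ge\lambda_*(\gamma_q/2)$, and $\gamma_{q+1}=\gamma_q$ otherwise. Then $\lambda_q\ge\lambda_*(\gamma_q)$ and $a_q\ge\lambda_q^{-1/3}$ for all $q$. Moreover $\lambda_q\to\infty$ and $\gamma_q\to0$, so that
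\begin{equation}\label{asym}
a_q=\lambda_q^{-1/3+o(1)},\qquad \lambda_{q+1}=\lambda_q^{1+o(1)}.
\end{equation}
Because $N_{q+1}\le N_q^{1+\gamma_q}$, we have
\begin{equation}\label{close}
a_{q+2}^2\ge a_{q+1}^2N_q^{-2(1+\gamma_q)/3}=a_qa_{q+1}N_q^{-1+4\gamma_q/3}\ge2a_qa_{q+1}N_q^{\gamma_q-1}.
\end{equation}
Hence the step takes a state of type $(\lambda_q,a_q,a_{q+1})$ to one of type $(\lambda_{q+1},a_{q+1},a_{q+2})$, with a factor of 2 to spare in the bounds for the stress.

As the initial state we take
\begin{equation}\label{init}
\h_0=y(t)\z,\qquad \F=f_0\z,\qquad R_0=-(\dot y-f_0)\,(\nabla\z+\nabla\z^{\rm T}),
\end{equation}
where $y$ is smooth, $1\le y\le2$, $|f_0|\le1$ and $|\dot y-f_0|\le a_1^2/2$. Equation (\ref{relax}) holds because $\cL(\nabla\z+\nabla\z^{\rm T})=-\z$. All quantities depend only on $x_1$ and $t$, so $D_{\h_0}$ annihilates them, and the state is of type $(\lambda_0,1,a_1)$.

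By (\ref{step}), $\|\h_{q+1}-\h_q\|\le a_qN_q^{-1/4}\le a_q/10$, and also $a_{q+1}\le a_q/10$. The condition $1/2\le|\h_q|\le3$ is therefore preserved. The fields $\h_q$ converge uniformly to a field $\h$, with
\begin{equation}\label{conv}
\|\h-\h_q\|\le a_q/9,\qquad \h=\h_0\quad\text{at } t=0 \text{ and } t=T .
\end{equation}
Since $R_q\to0$ uniformly, $\h$ solves (\ref{emhd}). For any $q$ we have $|\delta\h|\le a_q+a_q\lambda_qr$. Taking $\lambda_q\le1/r<\lambda_{q+1}$ and using (\ref{asym}), we see that $\h$ is of class $C^{1/3-}$.

For statement (i), take $f_0=0$ and let $y$ pass from $y_0$ to $y_1$ over a sufficiently long time $T$. Outside $[0,T]$, continue $\h$ by the steady fields $y_0\z$ and $y_1\z$.

For statement (ii), consider the Hall MHD equations
\[
\partial_t\uu+\dv(\uu\otimes\uu-\h\otimes\h)+\nabla p=0,\qquad
\partial_t\h+\rot[\h\times\uu]+\cL(\h\otimes\h)=0 ,
\]
with $\uu$ and $\h$ solenoidal. We work in the familiar class where the canonical ion vorticity $\h+\rot\uu$ vanishes, that is, $\uu=-\A$. The second equation and the curl of the first then both become (\ref{emhd}) with $\F=\cL(\A\otimes\A)$. The first equation itself follows, since a periodic curl-free field of zero mean is a gradient.

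At stage $q$ we use the force $\F_q=\cL(\A_q\otimes\A_q)=\A_q\cdot\nabla\h_q-\h_q\cdot\nabla\A_q$. It vanishes for (\ref{init}), and it is $O(a_q\lambda_q)$ because $\rot^{-1}$ is bounded in the supremum norm. It is thus admissible in (\ref{hyp}). To pass to the new force after each step, we add $\A\otimes\A-\A_+\otimes\A_+$ to $R_+$. This tensor has degree at most $N\lambda$. By (\ref{step}) it is $O(b/\lambda)$, and its gradient is $O(Nb)$. The ratios of these bounds to $b_+^2$ and $b_+^2\mu_+$ are at most $N/(a\lambda)$ and $N/(ab\lambda)$, and both are $O(\lambda^{-1/4})$. After a further increase of $\lambda_*$, the spare factor in (\ref{close}) accommodates the addition. The rest of the argument is unchanged.

For statement (iii), take $y=1$, $T=1$ and $f_0=a_1^2/2$. By (\ref{conv}) the solution extends periodically in time. Since $\rot\z=\z$ and $\|\h-\z\|\le1/9$,
\[
\bar\varepsilon_m=\bar\eta_m=f_0\langle\z\cdot\h\rangle\ge\tfrac89f_0>0 .
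\]
For any real nonzero $\varkappa$ and $\ell$, the field $\varkappa\h(\x/\ell,\varkappa t/\ell^2)$ is a solution with the force $\varkappa^2\ell^{-2}\F(\x/\ell)$. Its injection rates are $\varkappa^3\ell^{-2}\bar\varepsilon_m$ and $\varkappa^3\ell^{-1}\bar\eta_m$, and these take any pair of nonzero values. The laws (\ref{laws}) therefore hold with the prescribed fluxes.

The 4/5 law now gives $\langle|\delta\h|^3\rangle\ge|\bar\eta_m|r/2$ for small $r$, while $|\delta\h|\le C_\beta r^\beta$ for all $\beta<1/3$. For $p\ge3$ we use Jensen's inequality, and for $p<3$ the bound $\langle|\delta\h|^3\rangle\le(C_\beta r^\beta)^{3-p}\langle|\delta\h|^p\rangle$. We arrive at
\begin{equation}\label{zeta}
\lim_{r\to0}\frac{\log\langle|\delta\h|^p\rangle}{\log r}=\frac p3\qquad\text{for every }p>0 .
\end{equation}
This completes the proof of (i)--(iii).

If the solution in (iii) and its force are translated in space and time and rotated, all uniformly at random, one obtains a stationary, homogeneous and isotropic ensemble whose averages are $\langle\cdot\rangle$. Therefore both laws of \cite{chk} are realized by exact solutions, with independent fluxes of either sign. For $p=2$, Eq.~(\ref{zeta}) gives the exponent $2/3$ of the helical scaling $k^{-5/3}$ listed in \cite{chk}. None of the exponents has an intermittency correction.

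The solutions are smoother along their own field lines, as in the MHD result \cite{gs}. By (\ref{state}) and (\ref{conv}), $\|\h\cdot\nabla\h_q\|\lesssim a_q^2\lambda_q$. The increment of $\h$ over a length $s$ of any field line is thus $O(a_q+a_q^2\lambda_qs)$ for every $q$, which gives every H\"older exponent below $1/2$. Similarly, (\ref{dt}) bounds the increment over a time $s$ by $O(a_q+a_q^2\lambda_q^2s)$, which gives every exponent below $1/5$ in time.

The limits of these results should be stated. The endpoint exponent $1/3$ is not reached, and the helicity in (i) is not claimed to be monotone in time. The statements concern the ideal equations. For smooth solutions with magnetic diffusivity $\nu_m$, the Schwarz inequality bounds the rate of helicity dissipation by $(\nu_m\bar\varepsilon_m\langle\h^2\rangle)^{1/2}$, as in \cite{berger}. A nonzero $\bar\eta_m$ therefore cannot survive the limit $\nu_m\to0$ of such solutions if the energy and its dissipation rate stay bounded. The table compares the results with those for an ideal fluid.

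{\small
\[
\begin{array}{|c|c|c|}
\hline
 & \text{\bf Hydrodynamics} & \text{\bf EMHD}\\
\hline
\text{Invariant in the 4/5 law} & \text{energy} & \text{magnetic helicity}\\
\hline
\text{Conserved for }\beta>1/3 & \text{Ref.~\cite{cet}} & \text{Refs.~\cite{dkl,wyy}}\\
\hline
\text{Can change for }\beta<1/3 & \text{Ref.~\cite{isett}} & \text{statement (i)}\\
\hline
\text{Wave phases are constant along} & \text{trajectories} & \text{field lines}\\
\hline
\text{Nonlinear time at wavenumber }k & k^{-2/3} & k^{-5/3}\\
\hline
\end{array}
\]
}

\end{document}
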